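\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\A}{\mathbf A}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}
\newcommand{\Ch}{\mathsf X}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\Ht}{Ht}
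\DeclareMathOperator{\exc}{ex}
\DeclareMathOperator{\dist}{dist}

\title{Rational points of bounded height on quiver moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Manin's conjecture, with Peyre's constant and with equidistribution, for the moduli spaces of stable representations of an arbitrary acyclic quiver with coprime dimension vector, over any number field. The thin set that we remove is explicit. To this end, we attach a filtration to every rational point and study it through two numerical invariants. The filtration types that carry the main term form a fan which maps bijectively onto the dual of the effective cone, and each maximal cone yields a birational presentation of the moduli space in which the points can be counted.
\end{abstract}

\maketitle

\section{Introduction}

Since the work of Franke, Manin and Tschinkel \cite{FMT} and of Peyre \cite{Peyre95}, the number of rational points of bounded anticanonical height on a Fano variety, or on a variety close to being Fano, is expected to be governed by its geometry. An asymptotic formula is known for several classes of varieties. Among them are the following.

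\begin{itemize}
\item Flag varieties are treated in \cite{FMT}, \cite{Peyre95} by means of Eisenstein series.
\item Toric varieties are treated by Batyrev and Tschinkel \cite{BT98} by harmonic analysis. Salberger \cite{Salberger} gives a proof for split toric varieties over $\QQ$ with globally generated anticanonical bundle, using universal torsors.
\item The split del Pezzo surface of degree five is treated by de la Bret\`eche \cite{Breteche} over $\QQ$, and by Bernert and Derenthal \cite{BD} over number fields.
\end{itemize}

Flag varieties of type $A$, many toric varieties and the quintic del Pezzo surface are all moduli spaces of quiver representations in the sense of King \cite{King}. So are the Kronecker moduli spaces and the spaces of configurations of points in a projective space. Does the conjecture hold for every smooth projective moduli space of this kind? In view of the counterexample in \cite{BT96}, the conjecture is understood in the form of \cite{Peyre03}, which allows the removal of a thin set.

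\medskip

The purpose of this paper is to give a positive answer. Let $X$ be the moduli space attached to an acyclic quiver and a coprime dimension vector, let $r$ be its Picard rank and let $F$ be a number field. We prove in Theorem \ref{thm:main} that there is a thin set $Z_X\subset X(F)$ such that, for every anticanonical height,
\[
\#\{x\in X(F)\setminus Z_X \mid \Ht(x)\le B\}\sim \alpha(X)\,\tau(X(\A))\,B(\log B)^{r-1}.
\]
The constant is the one predicted by Peyre, and the points are equidistributed for the Tamagawa measure $\tau$. There is no restriction on the dimension or on the Picard rank. To our knowledge, the formula is new already for general Kronecker moduli spaces, see Corollary \ref{cor:examples}.

The space $X$ is the quotient of an open subset of a vector space $R$ by a reductive group $G$, so the counting function is an average of lattice point counts over $G(F)\backslash G(\A)$. Such averages, and their estimation on Siegel sets, go back to Siegel and Weil \cite{Weil65}, and they are central to Bhargava's counting method \cite{Bhargava}. The difficulty here is that the cusp cannot be discarded. Some of its regions give points of a thin set, whereas others carry a positive proportion of the main term. A point in the cusp comes with a filtration by subrepresentations, and in section \ref{sec:invariants} we attach to it two invariants, the degree and the excess, which control the size of its contribution.

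In section \ref{sec:structure} we consider the filtration types of excess zero which a general representation admits in exactly one way. The condition of excess zero is the Levi-movability of Belkale and Kumar \cite{BK}, and together with uniqueness it gives the well covering pairs of Ressayre \cite{Ressayre}. Such pairs are used there, and by Derksen and Weyman \cite{DW} for quivers, to describe the faces of the effective cone. We show that the degree maps these types bijectively onto the whole dual cone, Theorem \ref{thm:fan}. Each maximal cone presents $X$, away from codimension two, as the quotient of an open subset of an affine space by a group which need not be reductive, Proposition \ref{prop:cell}. In section \ref{sec:count} we count points in these presentations and show that all of them give the same density.

\medskip

\noindent{\bf Notation:} $F$ is a number field, $\OO$ is its ring of integers and $\A$ is its ring of adeles. Geometric statements are understood over $\overline F$. The character group of an algebraic group $\Gamma$ is denoted by $\Ch(\Gamma)$ and is written additively. A function $\varphi$ is a semi-invariant of weight $\chi$ if $\varphi(gx)=\chi(g)\varphi(x)$. A set of rational points is thin if it is contained in a finite union of proper closed subsets and of images of the rational points of irreducible varieties under dominant generically finite maps of degree at least two. We put $t_+=\max(t,0)$.

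\section{Background}
\label{sec:background}

We first recall the moduli spaces; see \cite{King} and \cite{Reineke}.

\begin{defn}
\label{def:moduli}
Let $Q$ be a finite quiver without oriented cycles, $d=(d_i)$ a dimension vector and $\theta$ an integral linear form with $\theta(d)=0$. We assume that $d$ is \emph{coprime}, that is, $\theta(\beta)\ne0$ for all dimension vectors $\beta\le d$ other than $0$ and $d$. Put
\[
R=\bigoplus_{i\to j}\Hom(F^{d_i},F^{d_j}),\qquad G=\Big(\prod_i\GL_{d_i}\Big)\Big/\Gm .
\]
The open subset $R^s\subset R$ of $\theta$-stable representations is a $G$-torsor over a smooth projective variety $X$, the \emph{quiver moduli space}. We always assume that $\dim X>0$.
\end{defn}

The $d_i$ have no common divisor. Hence a product of powers of the determinants splits the inclusion of $\Gm$, and $G$ is a direct factor of $\prod\GL_{d_i}$. It follows that $H^1(K,G)$ is trivial for every field $K\supset F$, and that $G$ has Tamagawa number one \cite{Weil82}. In particular $X(F)=R^s(F)/G(F)$.

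We will use the following consequence of Luna's results twice.

\begin{lem}
\label{lem:luna}
Let $V$ be the representation space of a quiver, and let $\Gamma$ be the corresponding product of general linear groups modulo scalars. Let $J$ be a nonzero semi-invariant defined over $F$, such that all invariant regular functions on $V_J=\{J\neq0\}$ are constant. Then there is $x_0\in V_J(F)$ with stabilizer $H=(\prod_k\GL_{m_k})/\Gm$, and there is an isomorphism $V_J\cong\Gamma\times^HN$ over $F$, where $N$ is the representation space of an acyclic quiver with dimension vector $(m_k)$. If the original dimension vector is indivisible, so is $(m_k)$.
\end{lem}

\proof
The affine variety $V_J$ has a unique closed orbit $\Gamma x_0$. Its stabilizer $H=\End(x_0)^\times/\Gm$ is reductive by Matsushima's theorem. Therefore $x_0=\bigoplus M_k^{m_k}$ with $\dim\Hom(M_k,M_l)=\delta_{kl}$, which also gives the last assertion. The normal space $N=\Ext^1(x_0,x_0)$ is the representation space of the quiver with $\dim\Ext^1(M_k,M_l)$ arrows from $k$ to $l$. By the slice theorem \cite{Luna}, it has only constant $H$-invariants. So this quiver has no oriented cycles, and in particular no loops.

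Each $M_k$ thus has an open orbit and can be defined over $F$. We choose $x_0$ accordingly and realize $N$ as an $H$-stable complement, over $F$, to the tangent space of the orbit. As $J(x_0)\ne0$, the function $J$ is $H$-invariant, hence constant on $x_0+N$. The resulting map $\Gamma\times^H(x_0+N)\to V_J$ is \'etale along the closed orbit and injective on it. Both quotients are points, so it is an isomorphism by Luna's fundamental lemma.
\endproof

Let $J$ be an equation of the divisorial part of $R\setminus R^s$. An invariant function on $R_J$ induces a regular function on $X$, so Lemma \ref{lem:luna} applies. Replacing $(R,G)$ by $(N,H)$, we may and will assume that
\begin{equation}
\label{eqn:codim}
\operatorname{codim}_R(R\setminus R^s)\ge2 .
\end{equation}
The form $\theta$ plays no further role. Besides (\ref{eqn:codim}), we only use that $Q$ is acyclic, that $d$ is indivisible and that $R^s\to X$ is a $G$-torsor.

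By (\ref{eqn:codim}) we have $\Pic X=\Ch(G)$, and the sections of the line bundle attached to $\chi$ are the semi-invariants of weight $\chi$ on $R$. The anticanonical class is the character $\delta=\det_R$. Put $r=\operatorname{rank}\Pic X$ and $\fa=\Hom(\Ch(G),\RR)$, with the Lebesgue measure $d\nu$ for which $\Hom(\Ch(G),\ZZ)$ has covolume one. Let $\cC\subset\fa$ be the dual of the closed effective cone $\Eff(X)$. It has nonempty interior, because $X$ is projective. We will see that $\delta>0$ on $\cC\setminus\{0\}$. Peyre's constant $\alpha(X)=\frac1{(r-1)!}\int_{\cC}e^{-\delta(\nu)}d\nu$ then satisfies
\begin{equation}
\label{eqn:alpha}
\int_{\nu\in\cC,\ \delta(\nu)\le\log B}e^{\delta(\nu)}d\nu\sim\alpha(X)B(\log B)^{r-1}.
\end{equation}

\vspace{3mm}

We turn to heights and measures. Affine spaces and unipotent groups carry their Tamagawa measures. On $G(\A)$ we use the Tamagawa measure $dg$, formed with the convergence factors $\zeta_v(1)^r$ and divided by $(\operatorname{Res}_{s=1}\zeta_F)^r$. Define $\deg:G(\A)\to\fa$ by $\chi(\deg g)=\log|\chi(g)|_{\A}$, and let $G(\A)^1$ be its kernel. That the Tamagawa number is one means that $\deg$ sends the measure on $G(F)\backslash G(\A)$ to $d\nu$.

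Fix an adelic metric on the canonical bundle of $X$. It defines a height $\Ht$ and Peyre's measure $\tau$ on $X(\A)$, whose convergence and normalizing factors are the inverses of those of $G$ \cite{Peyre95}. Let $\omega_R$ and $\omega_G$ be translation invariant volume forms over $F$. At $y\in R^s(F_v)$, the quotient $\omega_R/\omega_G$ is a nonzero vector in the fibre of the canonical bundle at the image $[y]$ of $y$. Let $\kappa_v(y)$ be its norm and put $\kappa=\prod\kappa_v$. The definitions give
\begin{equation}
\label{eqn:kappa}
\Ht([x])=\kappa(x)\ \text{ for }x\in R^s(F),\qquad \kappa(gy)=e^{\delta(\deg g)}\kappa(y),\qquad dy=\kappa(y)\,dg\,d\tau .
\end{equation}

Let $T\subset G$ be the diagonal torus and $\ft=\Hom(\Ch(T),\RR)$. Let $\ft^+$ be the closed dominant chamber and $\gamma$ the sum of the positive roots. For $\lambda\in\ft$, let $a(\lambda)\in T(\A)$ be the element which is trivial at the finite places, has the same positive real entries at all infinite places, and satisfies $|\chi(a(\lambda))|_{\A}=e^{\chi(\lambda)}$ for $\chi\in\Ch(T)$. Reduction theory \cite{Borel} and the Iwasawa decomposition of the Haar measure give the following.

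\begin{thm}
\label{thm:siegel}
There is a compact set $\Omega_0\subset G(\A)^1$ such that $G(\A)=G(F)a(\ft^+)\Omega_0$ and such that, for measurable $\Psi\ge0$,
\[
\int_{G(F)\backslash G(\A)}\Psi(g)\,dg\ll\int_{\ft^+}e^{-\gamma(\lambda)}\sup_{k\in\Omega_0}\Psi(a(\lambda)k)\,d\lambda .
\]
\end{thm}

Finally, we need two sieve statements. The first is due to Ekedahl \cite{Ekedahl}. We repeat his argument because our boxes have unequal sides.

\begin{lem}
\label{lem:sieve}
Consider the boxes of points $y\in\OO^n$ such that all conjugates of $y_i$ have absolute value at most $B_i$. Let the $B_i$ tend to infinity, with bounded ratios $\log B_i/\log B_j$.
\begin{itemize}
\item[(a)] Let $Y\subset\mathbb A^n_{\OO}$ be closed, with generic fibre of codimension at least two. The upper density of the points which reduce into $Y$ modulo some prime of norm greater than $M$ tends to zero as $M\to\infty$.
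\item[(b)] A thin set has density zero.
\end{itemize}
\end{lem}

\proof
$(a)$ We use induction on $n$, the case $n\le1$ being trivial. We may ignore finitely many primes and assume that $Y$ is irreducible. If its projection to the first $n-1$ coordinates $y'$ has codimension at least two, the induction hypothesis applies. Otherwise $Y$ lies in the zero set of an irreducible polynomial $p(y')$ and of a polynomial $q(y',y_n)$ whose leading coefficient $q_0(y')$ is prime to $p$.

We discard the points with $p(y')=0$, and, by induction, those for which a large prime divides both $p(y')$ and $q_0(y')$. Put $b=\min B_i$. For each remaining $y'$ there are $O(\log b)$ primes $\fp$ dividing $p(y')$. Each large one divides $q(y',y_n)$ for a proportion $O(1/N\fp+1/b)$ of the $y_n$. If $N\fp\le b$, then $\fp$ divides $p(y')$ for a proportion $O(1/N\fp)$ of the $y'$. The total proportion is $O(\sum_{N\fp>M}N\fp^{-2}+b^{-1}\log b)$.

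$(b)$ It is enough to treat one closed subset or one cover. By \cite[Theorem 3.6.2]{Serre}, there are $c<1$ and infinitely many primes modulo which the set meets at most a proportion $c$ of the residue classes. The boxes are equidistributed modulo any fixed ideal, and the claim follows.
\endproof

\section{Numerical invariants associated to filtrations}
\label{sec:invariants}

An element $\mu\in\ft^+$ assigns a real weight to each basis vector of each $F^{d_i}$. We normalize the weights to have sum zero, and we give $\ft$ the standard scalar product. Write $R_\mu^{\ge s}$, $R_\mu^0$, $\fg_\mu^{\ge s}$, and so on, for the sums of the corresponding weight spaces in $R$ and in $\fg=\operatorname{Lie}G$. We omit $\mu$ when it is clear. Let $P=LU$ be the parabolic subgroup with Lie algebra $\fg^{\ge0}=\fg^0\oplus\fg^{>0}$.

A representation $x$ lies in $R^{\ge0}$ exactly when the filtration by weights consists of subrepresentations. Its component $x^0\in R^0$ is then the associated graded representation. The fibre over $x\in R$ of the proper map
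\[
\eta_\mu:Y_\mu=G\times^PR^{\ge0}\longrightarrow R
\]
parametrizes the filtrations of $x$ of type $\mu$. The signs of the roots and of the weights of $R$ divide $\ft^+$ into finitely many relatively open rational cones, which we call \emph{cells}. The map $\eta_\mu$ depends only on the cell of $\mu$.

\medskip

{\em The degree.} We denote by $\deg\mu\in\fa$ the restriction of $\mu$ to $\Ch(G)$. Thus $\deg a(\mu)=\deg\mu$.

\medskip

{\em The excess.} Letting $w$ run over the weights of $T$ on $R$, with multiplicities, we put
\[
\exc(\mu)=\sum_w(-w(\mu))_+-\gamma(\mu).
\]
This function is continuous, and linear on the closure of each cell. Since $\delta=\sum w$, we have
\begin{equation}
\label{eqn:excess}
\sum_ww(\mu)_+-\gamma(\mu)=\delta(\mu)+\exc(\mu).
\end{equation}

\begin{lem}
\label{lem:excess}
If $\eta_\mu$ is dominant, then $\exc(\mu)\le0$. If moreover $\exc(\mu)=0$, then $\eta_\mu$ is generically finite.
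\end{lem}

\proof
By generic smoothness there is $x\in R^{\ge0}$ with $\fg x+R^{\ge0}=R$. For $s>0$ we have $\fg^{>-s}x\subset R^{>-s}$, so $\fg/\fg^{>-s}$ surjects onto $R/R^{>-s}$. Hence $c(s)=\dim\fg^{\le-s}-\dim R^{\le-s}$ is nonnegative. Now $\exc(\mu)=-\int_0^\infty c(s)ds$, and $c(s)=\dim Y_\mu-\dim R$ for small $s>0$.
\endproof

\begin{defn}
We denote by $\cA$ the set of $\mu\in\ft^+$ for which $\eta_\mu$ is dominant. We denote by $\Lambda\subset\cA$ the set of $\mu$ for which $\eta_\mu$ is birational and $\exc(\mu)=0$.
\end{defn}

\begin{lem}
\label{lem:closed}
The sets $\cA$ and $\Lambda$ are closed unions of cells, and $\delta>0$ on $\Lambda\setminus\{0\}$.
\end{lem}

\proof
On a cell of $\cA$ the excess is linear and nonpositive, so it vanishes either everywhere or nowhere. Hence $\Lambda$, like $\cA$, is a union of cells. If $\mu'$ is in the closure of the cell of $\mu$, then $\eta_\mu$ factors through $\eta_{\mu'}$. Thus $\cA$ is closed. If $\mu\in\Lambda$, then $\exc(\mu')=0$, and $\eta_{\mu'}$ is generically finite with a rational section. As $Y_{\mu'}$ is irreducible, $\eta_{\mu'}$ is birational.

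Let $\mu\in\Lambda$ and $x\in R^{\ge0}\cap R^s$. The stabilizer of $x$ is trivial, so $\fg^{\ge s}$ injects into $R^{\ge s}$. By (\ref{eqn:excess}),
\[
\delta(\mu)=\int_0^\infty(\dim R^{\ge s}-\dim\fg^{\ge s})\,ds\ge0 .
\]
If equality holds, then $\dim U=\dim R^{>0}$. The orbit $Ux$ is closed, so it is all of $x+R^{>0}$, and it contains $x^0$. Then $x^0$ has trivial stabilizer, which forces $\mu=0$.
\endproof

\section{The birational structure of the spaces of filtrations}
\label{sec:structure}

The Jacobian of $\eta_\mu$ at $[1,x]$ is, when source and target have the same dimension,
\[
J(x)=\det\big(\fg/\fg^{\ge0}\to R/R^{\ge0},\ \xi\mapsto\xi x\big).
\]
It is a semi-invariant of $P$ on $R^{\ge0}$, and its weight takes the value $-\exc(\mu)$ on $\mu$. Suppose that $\eta_\mu$ is birational, and let $R^\circ_\mu\subset R$ be the largest open set over which it is an isomorphism. Its complement has codimension at least two. By Zariski's main theorem,
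\begin{equation}
\label{eqn:open}
\eta_\mu^{-1}(R_\mu^\circ)=G\times^PR^{\ge0}_J,\qquad\text{where } R^{\ge0}_J=\{x\in R^{\ge0}\mid J(x)\ne0\}.
\end{equation}

\begin{lem}
\label{lem:jacobian}
Let $\mu\in\Lambda$, and let $\Delta\subset\Ch(P)$ be generated by the weights of the irreducible factors of $J$. Then $J(x)=J(x^0)$, the elements of $\Delta$ vanish on $\mu$, and restriction gives an isomorphism $\Ch(G)\cong\Ch(P)/\Delta$.
\end{lem}

\proof
The factors of $J$ are semi-invariants, because $P$ is connected. They are polynomials on $R^{\ge0}$, so their weights are nonnegative on $\mu$. Since $\exc(\mu)=0$, all these weights vanish on $\mu$, and the factors involve only the coordinates of $R^0$.

The group of $G$-linearized line bundles on $R^\circ_\mu$ is the same as on $R$, namely $\Ch(G)$. The group of $P$-linearized line bundles on $R_J^{\ge0}$ is the quotient of $\Ch(P)$ by the weights of the units, namely $\Ch(P)/\Delta$. These groups agree by (\ref{eqn:open}).
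\endproof

The main result of the section describes $\Lambda$ completely.

\begin{thm}
\label{thm:fan}
The map $\deg:\Lambda\to\cC$ is a bijection. Its inverse is piecewise linear and Lipschitz.
\end{thm}

\proof
Fix $x\in R(\overline F)$ outside the images of the finitely many maps $\eta_\mu$ which are not dominant. The types of the filtrations of $x$ are exactly the elements of $\cA$.

\medskip
{\em Step 1.} We show that $\Eff(X)$ is the cone dual to $\deg\cA$. In particular $\deg\Lambda\subset\cC$.

If $\mu\in\cA$, a nonzero semi-invariant of weight $\chi\in\Ch(G)$ does not vanish on $R_\mu^{\ge0}$, so $\chi(\mu)\ge0$. Conversely, suppose that $\chi\in\Ch(G)$ is nonnegative on $\cA$. Then it is nonnegative on every one-parameter subgroup under which $x$ has a limit. By King's form of the Hilbert--Mumford criterion \cite[Proposition 2.5]{King}, a positive multiple of $\chi$ is the weight of a nonzero semi-invariant. The cone dual to $\deg\cA$ is rational polyhedral, so this proves the claim.

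\medskip
{\em Step 2.} We prove injectivity.

Let $\mu,\mu'\in\Lambda$ have the same degree, and let $P$ be the parabolic subgroup of $\mu$. Let $\chi$ be a dominant character of $P$. By Lemma \ref{lem:jacobian}, there are $\overline\chi\in\Ch(G)$ and a unit $\varphi$ on $R^{\ge0}_J$ of weight $\chi-\overline\chi$, and we have $\chi(\mu)=\overline\chi(\mu)$. Let $V$ be the irreducible $G$-module with highest weight $\chi-\overline\chi$, and let $v$ be a highest weight vector. The formula
\[
[g,y]\longmapsto\varphi(y)\,gv
\]
defines a nonzero equivariant morphism $R^\circ_\mu\to V$. It extends to $R$, since the complement has codimension at least two.

As $\eta_{\mu'}$ is dominant, this morphism is nonzero on $R_{\mu'}^{\ge0}$. Being polynomial and equivariant, it maps $R_{\mu'}^{\ge0}$ into $V_{\mu'}^{\ge0}$. So some weight of $V$, and hence the highest one, is nonnegative on $\mu'$. Therefore
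\[
\chi(\mu')\ge\overline\chi(\mu')=\overline\chi(\mu)=\chi(\mu).
\]
The linear form $(\mu,\cdot)$ is a nonnegative combination of dominant characters of $P$. We obtain $(\mu,\mu')\ge|\mu|^2$, and by symmetry $(\mu,\mu')\ge|\mu'|^2$. Adding these inequalities gives $\mu=\mu'$.

\medskip
{\em Step 3.} We construct elements of $\Lambda$.

For $\chi\in\Ch(G)\otimes\RR$, regarded as a linear form on dimension vectors which vanishes on $d$, consider the slope $\chi(\beta)/\sum\beta_i$. Let $\mu(\chi)\in\cA$ be the type of the Harder--Narasimhan filtration of $x$, each graded piece being weighted by its slope. We recall Kempf's description \cite{Kempf} of this filtration. Let $p$ be the Harder--Narasimhan polygon of $x$. Any filtration $(x^{\ge s})$ of $x$, of type $\mu$, satisfies
\[
\chi(\mu)=\int_{\RR}\chi(x^{\ge s})\,ds\le\int_{\RR}p(\dim x^{\ge s})\,ds .
\]
The last integral is the scalar product of the weights of $\mu$ with those of $\mu(\chi)$, both listed in decreasing order. Hence
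\begin{equation}
\label{eqn:kempf}
\chi(\mu)-\tfrac12|\mu|^2\le\tfrac12|\mu(\chi)|^2,
\end{equation}
with equality only for the Harder--Narasimhan filtration weighted by its slopes.

In particular $\mu(\chi)$ does not depend on the choice of $x$, and the fibre of $\eta_{\mu(\chi)}$ over $x$ is one point. So $\eta_{\mu(\chi)}$ is birational. The graded representation $x^0$ has the same Harder--Narasimhan type as $x$, so the fibre over $x^0$ is also one point. By Zariski's main theorem $J(x^0)\ne0$. The weight of $J$ therefore vanishes on $\mu(\chi)$, and $\mu(\chi)\in\Lambda$.

\medskip
{\em Step 4.} We prove surjectivity.

By (\ref{eqn:kempf}), the convex function
\[
h(\chi)=\max_{\mu\in\cA}\big(\chi(\mu)-\tfrac12|\mu|^2\big)
\]
has the unique maximizer $\mu(\chi)$. It is therefore differentiable, with gradient $\deg\mu(\chi)$. It is nonnegative and positively homogeneous of degree two, and by Step 1 it vanishes exactly on $-\Eff(X)$.

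Let $\nu$ be an interior point of $\cC$. On the unit sphere, $-\chi(\nu)$ has a positive lower bound near the zero set of $h$, and $h$ has a positive lower bound elsewhere. So $h(\chi)-\chi(\nu)$ tends to infinity with $\chi$. At a point where it is minimal we have $\deg\mu(\chi)=\nu$. Since $\deg\Lambda$ is a finite union of closed polyhedral cones, it is all of $\cC$.

Finally, the inverse map is linear on each of finitely many closed cones which cover the convex set $\cC$. Hence it is Lipschitz.
\endproof

Together with Lemma \ref{lem:closed}, this shows that $\delta>0$ on $\cC\setminus\{0\}$. The cells of $\Lambda$ have dimension at most $r$, and we call \emph{maximal} those of dimension $r$. Their images are disjoint and cover $\cC$ up to a set of measure zero.

\begin{prop}
\label{prop:cell}
Let $\sigma$ be a maximal cell, and let $A\subset T$ be the subtorus corresponding to its linear span. There is $x_0\in R^0(F)$, with stabilizer $H$ in $L$, such that:
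\begin{itemize}
\item[(a)] $R^0_J=Lx_0$, and $H=(\prod\GL_{m_k})/\Gm$ with $\gcd(m_k)=1$.
\item[(b)] The centre of $H$ is $A$, and $\Ch(G)\to\Ch(H)$ is an isomorphism.
\item[(c)] For $W=x_0+R^{>0}$ and $H^+=HU$, we have $R^\circ_\sigma\cong G\times^{H^+}W$.
\end{itemize}
\end{prop}

\proof
The space $R^0$ is the representation space of a disjoint union of copies of $Q$, with group $L$. An $L$-invariant function on $R^0_J$ pulls back to a $P$-invariant function on $R_J^{\ge0}$. It thus defines a $G$-invariant function on $R^\circ_\sigma$, hence on $R$, and this is constant because $Q$ is acyclic. Lemma \ref{lem:luna} gives $R^0_J\cong L\times^HN$.

Comparing linearized line bundles and using Lemma \ref{lem:jacobian}, we get $\Ch(H)\cong\Ch(L)/\Delta\cong\Ch(G)$. So the centre of $H$ is a torus of dimension $r$. It contains $A$, which is central in $L$ and acts trivially on $R^0$. Hence it equals $A$, and it acts trivially on $N$. For a quiver without loops this means that $N=0$. This proves $(a)$ and $(b)$.

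The map $R_J^{\ge0}\to R^0_J=P/H^+$ has fibre $W$, so $(c)$ follows from (\ref{eqn:open}).
\endproof

We can now specify the points to be removed.

\begin{defn}
\label{def:thin}
Let $Z\subset R(F)$ be the union of the following finitely many sets:
\begin{itemize}
\item $\eta_\mu(Y_\mu(F))$, where $\eta_\mu$ is not dominant;
\item $\eta_\mu(Y_\mu(F))$, where $\eta_\mu$ is dominant and generically finite of degree at least two;
\item $(R\setminus R^\circ_\sigma)(F)$, where $\sigma$ is a maximal cell.
\end{itemize}
It is stable under $G(F)$. We denote by $Z_X$ the image of $Z\cap R^s(F)$ in $X(F)$.
\end{defn}

\begin{lem}
\label{lem:thin}
The set $Z_X$ is thin in $X$. For each maximal cell, $Z\cap W(F)$ is thin in $W$, and $W\setminus R^s$ has codimension at least two in $W$.
\end{lem}

\proof
The irreducible variety $\eta_\mu^{-1}(R^s)\subset R^s\times G/P$ descends to a subvariety of the associated flag bundle over $X$. This gives the first assertion.

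By Proposition \ref{prop:cell}, the maps $G\times W\to R^\circ_\sigma$ and $G\times\eta_\mu^{-1}(W)\to\eta_\mu^{-1}(R^\circ_\sigma)$ are torsors under the connected group $H^+$. So an invariant closed subset of $R$ meets $W$ in at least its own codimension. Also, if $\eta_\mu$ is dominant and generically finite, then $\eta_\mu^{-1}(W)$ is irreducible and has the same degree over $W$.
\endproof

\section{Computation of the number of points}
\label{sec:count}

By a \emph{test function} we mean a function on $R(\A)$ of the form
\[
f=f_S\otimes\bigotimes_{v\notin S}\mathbf 1_{R^s(\OO_v)},
\]
where $S$ is a sufficiently large finite set of places and $f_S\ge0$ is continuous with compact support in $\prod_{v\in S}R^s(F_v)$. Fix such an $f$. For a measurable set $I\subset\fa$ put
\[
m_f(I)=\int_{\substack{g\in G(F)\backslash G(\A)\\ \deg g\in I}}\ \sum_{x\in R(F)\setminus Z}f(g^{-1}x)\,dg .
\]
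This is an integral over $G(F)$-classes of pairs $(x,g)$. Our aim is to evaluate it on $I_B=\{\nu\in\fa\mid\delta(\nu)\le\log B\}$.

\subsection{The contribution of the types far from $\Lambda$} \

\vspace{3mm}

\noindent
We say that a class is \emph{$D$-close} if it has a representative $(x,a(\lambda)k)$ with $\lambda\in\ft^+$, $k\in\Omega_0$ and $\dist(\lambda,\Lambda)\le D$.

\begin{prop}
\label{prop:tail}
There is $c>0$ such that, for all $I$,
\[
m_f(I)\ll\int_Ie^{\delta(\nu)-c\dist(\nu,\cC)}\,d\nu .
\]
The contribution of the classes which are not $D$-close satisfies the same bound with an additional factor $e^{-cD}$.
\end{prop}

\proof
Let $\lambda\in\ft^+$ and $k\in\Omega_0$. The points $x$ which contribute at $g=a(\lambda)k$ lie in $a(\lambda)C$, for a fixed compact set $C\subset R(\A)$. Their number is $O(\exp\sum_ww(\lambda)_+)$.

Suppose that one of them is not in $Z$. By the product formula, $w(\lambda)$ is bounded below by a fixed constant for every weight $w$ occurring in $x$. So $\lambda$ is at bounded distance from the polyhedral cone
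\[
C(x)=\{\mu\in\ft^+\mid x\in R_\mu^{\ge0}\},
\]
for which there are only finitely many possibilities. For $\mu\in C(x)$ we have $x\in\eta_\mu(Y_\mu(F))$. Since $x\notin Z$, the map $\eta_\mu$ is dominant, and $\exc(\mu)\le0$ by Lemma \ref{lem:excess}. If $\exc(\mu)=0$, then $\eta_\mu$ is generically finite. Its degree is one, again because $x\notin Z$, and so $\mu\in\Lambda$.

Now $C(x)$ is a union of closed cells. On each of them the excess is linear and nonpositive, so it is at most a negative multiple of the distance to the face on which it vanishes. This face lies in $\Lambda$. We conclude that
\[
\exc(\lambda)\le-c_1\dist(\lambda,\Lambda)+O(1)
\]
for some $c_1>0$. By Theorem \ref{thm:siegel} and (\ref{eqn:excess}),
\[
m_f(I)\ll\int_{\deg\lambda\in I}e^{\delta(\lambda)-c_1\dist(\lambda,\Lambda)}\,d\lambda .
\]
For the classes which are not $D$-close, the integral can be restricted to $\dist(\lambda,\Lambda)>D$.

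For $\nu\in\fa$, let $\mu_\nu\in\Lambda$ lie over the point of $\cC$ nearest to $\nu$. The Lipschitz property in Theorem \ref{thm:fan} shows that, when $\deg\lambda=\nu$,
\begin{equation}
\label{eqn:lipschitz}
|\lambda-\mu_\nu|+\dist(\nu,\cC)\ll\dist(\lambda,\Lambda).
\end{equation}
Both assertions follow by integrating first along the fibres of $\deg$.
\endproof

\subsection{The contribution of a maximal cell} \

\vspace{3mm}

\noindent
Fix a maximal cell $\sigma$, with the notation of Proposition \ref{prop:cell}, and a closed cone $\sigma'\subset\sigma\cup\{0\}$ of dimension $r$. Let $\delta^+$ be the sum of the weights of $R^{>0}$. Since the excess vanishes on $\sigma$, we have
\begin{equation}
\label{eqn:characters}
\delta^+=\delta+\gamma\quad\text{on the linear span of }\sigma .
\end{equation}
For $g\in G(\A)$ put
\[
\Phi(g)=\int_{W(\A)}f(g^{-1}y)\,dy .
\]
This function is left invariant under $H(F)U(\A)$. For $\mu$ in the span of $\sigma$, it satisfies $\Phi(a(\mu)g)=e^{\delta^+(\mu)}\Phi(g)$.

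\begin{lem}
\label{lem:lattice}
As $\mu$ tends to infinity in $\sigma'$, we have
\[
e^{-\delta^+(\mu)}\sum_{y\in W(F)\setminus Z}f(g^{-1}a(\mu)^{-1}y)\longrightarrow\Phi(g),
\]
uniformly for $g$ in a compact subset of $G(\A)$.
\end{lem}

\proof
Enlarge $S$ so that $x_0$ and the compact set are integral outside $S$. The element $a(\mu)$ fixes $x_0$. For the points $y$ which contribute, $y-x_0$ lies in a fixed lattice of $R^{>0}(F)$, and in a box with sides of order $e^{w(\mu)/[F:\QQ]}$. As $\mu\in\sigma'$, the numbers $w(\mu)$ for the weights of $R^{>0}$ tend to infinity with bounded ratios. After a fixed change of scale, we are in the situation of Lemma \ref{lem:sieve}.

Let $f^M$ be obtained from $f$ by replacing $R^s(\OO_v)$ with $R(\OO_v)$ at the places outside $S$ of norm greater than $M$. It is continuous with compact support on $R(\A)$. For $f^M$, and for the sum over all of $W(F)$, the assertion is the convergence of Riemann sums. It is uniform in $g$ by equicontinuity.

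By Lemmas \ref{lem:thin} and \ref{lem:sieve}$(b)$, omitting $Z$ does not change the limit. By Lemmas \ref{lem:thin} and \ref{lem:sieve}$(a)$, replacing $f^M$ by $f$ changes the normalized sums by an amount whose upper limit tends to zero as $M\to\infty$. The integrals for $f^M$ converge uniformly to $\Phi(g)$, since $W(\OO_v)\setminus R^s(\OO_v)$ has relative measure $O(Nv^{-2})$.
\endproof

Put $\mathcal Q=H(F)U(\A)\backslash G(\A)^1$. We write the points of $H^+(F)\backslash G(\A)$ as $g=u\,a(\mu)g_1$, with $u\in U(F)\backslash U(\A)$, $\mu$ in the span of $\sigma$ and $g_1\in\mathcal Q$. Conjugation by $a(\mu)$ multiplies the measure of $U(\A)$ by $e^{\gamma(\mu)}$. Hence
\begin{equation}
\label{eqn:measure}
dg=e^{-\gamma(\mu)}\,du\,d\nu\,dg_1,\qquad\nu=\deg\mu,
\end{equation}
for a suitable invariant measure $dg_1$ on $\mathcal Q$. The next lemma shows that the density of points does not depend on the cell.

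\begin{lem}
\label{lem:volume}
We have $\int_{\mathcal Q}\Phi(g_1)\,dg_1=\int_{R(\A)}f$.
\end{lem}

\proof
The map $\pi:G\times W\to R^\circ_\sigma$, $(g,y)\mapsto g^{-1}y$, is a torsor under $H^+$, acting by $h(g,y)=(hg,hy)$. A right invariant volume form on $H^+$ defines a volume form $\omega_{H^+}$ along the fibres. Compare the two volume forms
\[
\omega_G\wedge\omega_W\qquad\text{and}\qquad\delta(g)\,\pi^*\omega_R\wedge\omega_{H^+}.
\]
Their ratio is a unit on $G\times W$, hence a constant times a character of $G$. Under $A$, the first form has weight $\delta^+$ and the second has weight $\delta+\gamma$. By (\ref{eqn:characters}) the character is trivial on $A$, so it is trivial by Proposition \ref{prop:cell}$(b)$. The constant does not affect adelic measures.

The groups $G$ and $H$ have the same characters, and so the same convergence and normalizing factors. The map $\pi$ is surjective on adelic points, by the triviality of $H^1(F_v,H^+)$ and Lang's theorem. Also $R_\sigma^\circ(\A)$ has full measure in $R(\A)$, because $R\setminus R^\circ_\sigma$ has codimension at least two. Finally, the right Haar measure on $H^+(\A)=U(\A)H(\A)$ is the product measure, and $U$ and $H$ have Tamagawa number one. So $\deg$ sends the measure on $H^+(F)\backslash H^+(\A)$ to $d\nu$.

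Integrating along the fibres of $\pi$, we obtain for every $\psi\in C_c(\fa)$
\[
\int_{H^+(F)\backslash G(\A)}\psi(\deg g)\Phi(g)\,dg=\int_{R(\A)}f\cdot\int_{\fa}\psi(\nu)e^{\delta(\nu)}d\nu .
\]
By (\ref{eqn:measure}) and (\ref{eqn:characters}), the left side also equals $\int_{\mathcal Q}\Phi\cdot\int_{\fa}\psi(\nu)e^{\delta(\nu)}d\nu$.
\endproof

\begin{prop}
\label{prop:main}
As $B\to\infty$,
\[
m_f(I_B\cap\deg\sigma')=\Big(\int_{R(\A)}f+o(1)\Big)\int_{I_B\cap\deg\sigma'}e^{\delta(\nu)}d\nu .
\]
\end{prop}

\proof
We have $R(F)\setminus Z\subset R_\sigma^\circ(F)=G(F)\times^{H^+(F)}W(F)$. Therefore
\[
m_f(I)=\int_{\substack{g\in H^+(F)\backslash G(\A)\\ \deg g\in I}}\ \sum_{y\in W(F)\setminus Z}f(g^{-1}y)\,dg .
\]
Take $I=I_B\cap\deg\sigma'$ and put $V(B)=\int_Ie^{\delta(\nu)}d\nu$. By Proposition \ref{prop:tail}, bounded degrees contribute $O(1)=o(V(B))$.

Let $\Omega\subset G(\A)^1$ be compact, with image $\overline\Omega\subset\mathcal Q$. We may take $u$ in a fixed compact subset of $U(\A)$, and then $a(\mu)^{-1}u\,a(\mu)$ stays in a compact set for $\mu\in\sigma'$. By Lemma \ref{lem:lattice}, (\ref{eqn:measure}) and (\ref{eqn:characters}), the region $g_1\in\overline\Omega$ contributes $(\int_{\overline\Omega}\Phi+o(1))V(B)$.

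\medskip
{\em Claim.} Given $D$, if $\Omega$ is large enough, this region contains all contributing $D$-close classes whose degree lies in $\deg\sigma'$ and is sufficiently large.
\medskip

Let the degree be $\deg\mu$, with $\mu\in\sigma'$. By (\ref{eqn:lipschitz}), the class has a representative $(x,a(\mu)k)$ with $k$ in a compact subset of $G(\A)^1$ which depends only on $D$. So $a(\mu)^{-1}x$ lies in a fixed compact set. For large $\mu$, the product formula gives $x\in R^{\ge0}$. Moreover, $x^0$ lies in a fixed finite subset of $R^0(F)$.

Since $x\notin Z$, we have $x\in R^\circ_\sigma$, and so $J(x^0)=J(x)\ne0$. By Proposition \ref{prop:cell}$(a)$ and the triviality of $H^1(F,H)$, we can write $x^0=lx_0$ with $l$ in a fixed finite subset of $L(F)$. The element $l$ commutes with $a(\mu)$. Hence the class is represented by $(l^{-1}x,a(\mu)l^{-1}k)$, where $l^{-1}x\in W(F)$. This proves the claim.

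By Proposition \ref{prop:tail}, the complement of the region contributes $O(e^{-cD})V(B)+o(V(B))$. We let $B$, then $\Omega$, and then $D$ tend to infinity, and conclude by Lemma \ref{lem:volume}.
\endproof

\subsection{The asymptotic formula} \

\vspace{3mm}

\noindent
It remains to add up the contributions of the cells.

\begin{thm}
\label{thm:main}
Let $X$ be a quiver moduli space as in Definition \ref{def:moduli}, of Picard rank $r$, and let $F$ be a number field. Let $Z_X$ be the thin set of Definition \ref{def:thin}. For every adelic metric on the anticanonical bundle and every continuous function $\phi$ on $X(\A)$,
\[
\lim_{B\to\infty}\frac1{B(\log B)^{r-1}}\sum_{\substack{x\in X(F)\setminus Z_X\\ \Ht(x)\le B}}\phi(x)=\alpha(X)\int_{X(\A)}\phi\,d\tau .
\]
\end{thm}

\proof
The reduction to (\ref{eqn:codim}) does not change $X$, so the preceding results apply. We first show that every test function satisfies
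\begin{equation}
\label{eqn:total}
m_f(I_B)=\Big(\alpha(X)\int_{R(\A)}f+o(1)\Big)B(\log B)^{r-1}.
\end{equation}
By Proposition \ref{prop:tail}, the degrees outside $\cC$ contribute $o(B(\log B)^{r-1})$. Given $\varepsilon>0$, Theorem \ref{thm:fan} allows us to choose cones $\sigma'$ in the maximal cells whose images are disjoint away from the origin and cover $\cC\cap\{\delta\le1\}$ up to volume $\varepsilon$. By Proposition \ref{prop:tail} again, the rest of $\cC$ contributes $O(\varepsilon B(\log B)^{r-1})$. Now (\ref{eqn:total}) follows from Proposition \ref{prop:main} and (\ref{eqn:alpha}).

By linearity and uniform approximation, we may assume that $\phi\ge0$ depends only on finitely many places. For almost all $v$, the map $R^s(\OO_v)\to X(F_v)$ is surjective, its fibres are $G(\OO_v)$-orbits, and $\kappa_v=1$ on $R^s(\OO_v)$. For every $v$, the map $R^s(F_v)\to X(F_v)$ is a principal $G(F_v)$-bundle over a compact space. Hence there is a test function $f$ such that
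\[
\int_{G(\A)}f(g^{-1}y)\,dg=\phi([y])\qquad\text{for all }y\in R^s(\A).
\]
By (\ref{eqn:kappa}), the sum in the statement equals
\[
\int_{G(F)\backslash G(\A)}\ \sum_{x\in R^s(F)\setminus Z}f(g^{-1}x)\,\mathbf 1\big[e^{\delta(\deg g)}\kappa(g^{-1}x)\le B\big]\,dg .
\]

Write $f$ as a finite sum of test functions $f_j$ such that $t_j\le\kappa\le(1+\varepsilon)t_j$ on the support of $f_j$, for constants $t_j>0$. The integral lies between $\sum_jm_{f_j}(I_{B/((1+\varepsilon)t_j)})$ and $\sum_jm_{f_j}(I_{B/t_j})$. We apply (\ref{eqn:total}) and let $\varepsilon\to0$. The required limit is $\alpha(X)\int f(y)\kappa(y)^{-1}dy$, which equals $\alpha(X)\int\phi\,d\tau$ by (\ref{eqn:kappa}).
\endproof

The Galois action on the geometric Picard group of $X$ is trivial. So for $\phi=1$ the right side is Peyre's constant.

\begin{cor}
\label{cor:examples}
The conjecture of Manin and Peyre holds, outside a thin set and over every number field, for the following varieties:
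\begin{itemize}
\item[(a)] the positive-dimensional Kronecker moduli spaces of stable $n$-tuples of $d_2\times d_1$ matrices with $\gcd(d_1,d_2)=1$, where the order of growth is $B$;
\item[(b)] the quotients $(\PP^{k-1})^n/\!/\mathrm{PGL}_k$ for the symmetric linearization, with $k\ge2$, $n\ge k+2$ and $\gcd(n,k)=1$, where the order of growth is $B(\log B)^{n-1}$.
\end{itemize}
\end{cor}

\proof
These are the moduli spaces of the Kronecker quiver and of the subspace quiver, so it only remains to find $r$. In $(a)$ the group $\Ch(G)$ has rank one, and hence $r=1$.

In $(b)$, an $n$-tuple of nonzero vectors is unstable when a subspace of some dimension $0<j<k$ contains $m>nj/k$ of them. This condition has codimension $(m-j)(k-j)$. The value one would require $m=k$ and $j=k-1$, which is excluded by $n\ge k+2$. So (\ref{eqn:codim}) holds and $r=n$.
\endproof

\begin{ex}
We show how the cusp enters the constant for the quintic del Pezzo surface, which is the case $k=2$, $n=5$ of $(b)$. An element of $\ft^+$ acts on the $i$-th vector with weights $\nu_i\pm s$, where $s\ge0$. Its degree is $(\nu_1,\dots,\nu_5)$, and we have $\gamma=2s$, $\delta=2\sum\nu_i$ and $d\nu=2\,d\nu_1\cdots d\nu_5$. The cone $\cC$ is given by $\nu_i+\nu_j\ge0$ for $i\ne j$.

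There are six maximal cells. One is given by $s=0$ and $\nu_i>0$ for all $i$. The other five lie in the cusp. They are given by $s=-\nu_j>0$ and $\nu_i>s$ for $i\ne j$, and they correspond to the subrepresentation generated by the $j$-th vector. We find
\[
\alpha(X)=\frac2{4!}\Big(\frac1{32}+5\cdot\frac1{96}\Big)=\frac1{144},
\]
the known value. The five cells in the cusp carry five eighths of the points.
\end{ex}

\end{document}
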